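\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{existence}{Existence Theorem}
\newtheorem*{counting}{Counting Theorem}
\newtheorem*{simpleorbits}{Characterization of simple orbits}
\newtheorem*{hyperbolic}{Characterization of hyperbolic manifolds}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The Goldman bracket of an Anosov flow]{The Goldman bracket of an Anosov flow on a three-manifold with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

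\begin{abstract}
We construct a Lie bracket on the closed orbits of every co-oriented skew Anosov flow on a closed three-manifold. Such flows exist on many hyperbolic three-manifolds. For the geodesic flow of a hyperbolic surface the bracket is Goldman's. We use it to count intersections of closed orbits with Birkhoff annuli, to characterize simple closed orbits, and to recognize when the manifold is hyperbolic.
\end{abstract}
\maketitle

\section{Introduction}

Goldman \cite{Goldman} showed that the directed closed geodesics of a hyperbolic surface form the basis of a Lie algebra. Each crossing of two geodesics contributes their loop product, with a sign, to their bracket. Chas and Kabiraj \cite{CK} described these terms by zigzag curves in the hyperbolic plane, and deduced that the bracket recognizes simple geodesics.

Directed closed geodesics are also the closed orbits of an Anosov flow on a three-manifold, the unit tangent bundle. We show that the Lie algebra belongs to the flow, and exists when there is no underlying surface.

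An Anosov flow on a closed three-manifold $M$ is \emph{skew} if its weak stable foliation, lifted to the universal cover, has leaf space $\R$, and the flow is not orbit equivalent to a suspension. Up to orbit equivalence, the skew flows are exactly the contact Anosov flows \cite{Barbot3,Marty}. Many of them live on hyperbolic manifolds \cite{Fenley,FH}. We call the flow \emph{co-oriented} if its weak stable foliation is co-oriented, which can always be arranged in a cover of degree at most two. Closed orbits include iterates, and $x^n$ denotes $x$ traversed $n$ times.

\begin{existence}
For every co-oriented skew Anosov flow on a closed three-manifold, the sum \eqref{eq:bracket} is finite and defines a Lie bracket on the free abelian group generated by the closed orbits. This Lie algebra has trivial center. For the geodesic flow of a closed oriented hyperbolic surface, it is the Goldman Lie algebra of non-trivial free homotopy classes.
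\end{existence}

The bracket carries three-dimensional information. Every closed orbit $x$ has a companion $\bar x$, freely homotopic to the inverse of $x$. The two bound a \emph{Birkhoff annulus} $A(x)$, an immersed annulus whose interior is transverse to the flow. Let $i^+(x,y)$ be the number of times that the closed orbit $y$ passes through the interior of $A(x)$. A non-power orbit $x$ is \emph{simple} if $i^+(x,x)=0$. For a geodesic flow, $i^+(x,y)+i^+(y,x)$ is the geometric intersection number, and simple has its usual meaning. The next three results hold for every flow as in the Existence Theorem.

\begin{counting}
Given non-power closed orbits $x$ and $y$, there is an $N$ with the following property. If $p,q\ge N$ and $x^p\ne y^q$, then exactly $i^+(x,y)$ closed orbits appear in $[x^p,y^q]$ with coefficient $pq$, exactly $i^+(y,x)$ appear with coefficient $-pq$, and no others appear.
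\end{counting}

\begin{simpleorbits}
For a non-power closed orbit $x$ the following are equivalent:
\begin{enumerate}
\item $x$ is simple;
\item $[x^p,x^q]=0$ for all $p,q\ge1$;
\item $[x,x^n]=0$ for infinitely many $n\ge1$.
\end{enumerate}
\end{simpleorbits}

The \emph{chain} of a non-power closed orbit $x$ is the set of closed orbits freely homotopic to a positive or negative power of $x$.

\begin{hyperbolic}
Suppose that $M$ is not Seifert fibered. Then $M$ is hyperbolic if and only if no chain spans an abelian subalgebra.
\end{hyperbolic}

\begin{remark}
Our exponents depend on the orbits. For surfaces, a single $n\ge2$ suffices in (3) by \cite{CK}. We do not know whether this holds for all flows. The Turaev cobracket \cite{Turaev} is not treated here.
\end{remark}

The construction takes place on the leaf space $\R$. A closed orbit is recorded by an element of $\pi_1(M)$ together with an interval that it moves to the right. Two such intervals contribute to the bracket when their endpoints alternate. There are infinitely many such pairs, but almost all of them give a product with no fixed point, and we discard those terms.

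The main work is the Jacobi identity. Distinct orbits do not meet in $M$, so there is no point at which to concatenate them. We replace an orbit by the graph of its group element over its interval. These graphs are plane curves that do cross, and a product is represented by a zigzag made of two of them. Goldman's cancellation argument then applies formally, and a compactness argument shows that all the sums in it are finite.

\subsection{History of extensions of the Goldman bracket}
Chas and Sullivan \cite{CS} extended the bracket to oriented manifolds of every dimension, with three-manifolds as a motivation (see \cite[\S1.1]{CK}). In dimension three their string bracket has degree $-1$, so it vanishes on classes of loops. Chas and Kabiraj \cite{CK2} recently suggested that the geometry behind these operations might be relevant to geometric manifolds of higher dimension.

Chas and Gadgil \cite{CG} defined the bracket for two-dimensional orbifolds using axes of Fuchsian groups. Labourie \cite{Labourie} related it to a Poisson algebra of pairs of points on a circle. In symplectic field theory, Cieliebak and Latschev \cite{CL} described operations on closed Reeb orbits that count holomorphic curves, and related them to the Goldman--Turaev operations for unit cotangent bundles. Their work suggests that contact Anosov flows should carry a structure like ours. We use neither holomorphic curves nor a symplectic filling, and we prove no comparison with their operations.

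Our setting is the structure theory of Barbot \cite{Barbot1,Barbot2} and Fenley \cite{Fenley}. Thurston \cite{Thurston} recast it in terms of extended convergence groups, and also studied intersection numbers of currents in this setting. The product of two closed orbits appears geometrically in Fried's pairs of pants \cite{Fried}.

\subsection{Relation between the bracket and intersections}
On surfaces, the bracket with a simple curve detects disjointness \cite{Goldman} and counts intersections \cite{Chas}. Brackets of powers count self-intersections on surfaces with boundary \cite{CKr}. Simplicity is detected by $[x,x^n]$ and by $[x,\bar x]$ \cite{APPR,CK}, and Wakuda \cite{Wakuda} gave related criteria for disjointness. The closest precedent for the Counting Theorem is the theorem of Chas and Gadgil \cite{CG} on large powers in orbifolds. For flows, Barbot \cite{Barbot2} and Barthelm\'e and Fenley \cite{BF} studied when Birkhoff annuli and chains of them can be embedded.

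\section{Goldman Lie algebra of a flow}

\subsection{The action on the line}
Fix a co-oriented skew Anosov flow on a closed connected three-manifold $M$, and put $\Gamma=\pi_1(M)$. We use the following facts from \cite{Barbot1,Fenley}; see also \cite[\S2]{BF} and \cite[\S2.1]{BM}. The manifold $M$ is orientable, with universal cover $\R^3$. The weak stable leaf space can be identified with $\R$ so that $\Gamma$ acts by increasing homeomorphisms commuting with $t\mapsto t+1$. The space of orbits of the lifted flow is
\[
\Orb=\{(a,b)\in\R^2: a<b<a+1\},
\]
with the diagonal action, where $b$ is the weak stable leaf of the orbit. Moreover:
\begin{enumerate}[label=(F\arabic*)]
\item A non-trivial element with a fixed point has exactly two fixed points in $[0,1)$, one attracting and one repelling. The stabilizer of a point of $\R$ is trivial or infinite cyclic.
\item The points of $\Orb$ with non-trivial stabilizer, called \emph{periodic}, are the lifts of the closed orbits. They are dense, and the $\Gamma$-orbit of each is closed and discrete in $\Orb$.
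\end{enumerate}
We record three consequences of (F1).
\begin{enumerate}[label=(\alph*)]
\item Non-trivial elements with a common fixed point have the same fixed set.
\item An element with a fixed point moves every point by less than $1$.
\item Let $g,h\neq1$ have fixed points. If $g$ takes a fixed point of $h$ to a fixed point of $h$, then $g$ and $h$ have the same fixed set.
\end{enumerate}
For (c), apply (a) to $h$ and $ghg^{-1}$ to see that $g$ preserves the discrete fixed set of $h$. Since $g$ is increasing and has bounded orbits, it fixes this set pointwise.

\subsection{Axes and the bracket}
An \emph{axis} is a pair $X=(g,I)$, where $g\in\Gamma$ and $I=(a,b)$ is a bounded component of $\{t:gt>t\}$. We also regard $I$ as the periodic point $(a,b)$ of $\Orb$. Put
\[
\gamma X=(\gamma g\gamma^{-1},\gamma I),\qquad X^n=(g^n,I),\qquad \bar X=(g^{-1},(b,a+1)).
\]
Closed orbits correspond bijectively to $\Gamma$-orbits of axes, and $X^n$ and $\bar X$ give $x^n$ and $\bar x$. The orbit is non-power when $g$ generates the stabilizer of $I$. A non-power axis is determined by its left endpoint, and also by its right endpoint.

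If $(g,I)$ is an axis of $x$, put $\tilde x=\Gamma/\la g\ra$. We view $\tilde x$ as the set of axes of $x$, each listed $m$ times when $x$ is the $m$th iterate of a non-power orbit. Throughout, we write
\[
X=(g,I),\quad I=(a,b),\qquad Y=(h,J),\quad J=(c,d).
\]

Suppose that $v\in\Gamma$ and $vt>t$. If $v$ has a fixed point, let $\la v,t\ra$ be the closed orbit given by the axis of $v$ whose interval contains $t$. If $v$ has no fixed point, put $\la v,t\ra=0$. Then
\begin{equation}\label{eq:rules}
\la\gamma v\gamma^{-1},\gamma t\ra=\la v,t\ra,\qquad \la v,u\ra=\la v,t\ra\ \text{ for } u\in[t,vt].
\end{equation}
If two elements $g,h$ both move $t$ to the right, then $t<ht<hgt$, so
\begin{equation}\label{eq:swap}
\la gh,t\ra=\la hg,ht\ra=\la hg,t\ra.
\end{equation}
When $I\cap J\ne\emptyset$, the \emph{loop product} is $\la X*Y\ra=\la gh,t\ra$ for any $t\in I\cap J$. It does not depend on $t$, and it is symmetric in $X$ and $Y$. Define
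\[
\epsilon(X,Y)=\begin{cases}+1&\text{if } a<c<b<d,\\ -1&\text{if } c<a<d<b,\\ 0&\text{otherwise,}\end{cases}
\]
and call $X,Y$ \emph{linked} if $\epsilon(X,Y)\neq0$. The \emph{bracket} of two closed orbits is the following sum over linked pairs:
\begin{equation}\label{eq:bracket}
[x,y]=\sum_{(X,Y)\in\Gamma\backslash(\tilde x\times\tilde y)}\epsilon(X,Y)\,\la X*Y\ra .
\end{equation}
By (a), $\Gamma$ acts freely on linked pairs. Therefore
\begin{equation}\label{eq:powers}
[x^p,y^q]=pq\sum_{(X,Y)\in\Gamma\backslash(\tilde x\times\tilde y)}\epsilon(X,Y)\,\la X^p*Y^q\ra .
\end{equation}

\subsection{Intersection numbers}
A linked pair \emph{crosses} if $I\cup J$ has length less than $1$, and \emph{wraps} if this length is greater than $1$. Length $1$ is excluded by (a).

The pair crosses with sign $+1$ exactly when the point $(c,d)$ lies in the \emph{lozenge} $(a,b)\times(b,a+1)$, whose corners are $X$ and $\bar X$. The interior of a lift of the Birkhoff annulus $A(x)$ projects bijectively to this lozenge \cite{Barbot2}. Thus $i^+(x,y)$ is the number of $\Gamma$-orbits of crossing pairs of sign $+1$ in $\tilde x\times\tilde y$. We take this as its definition.

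\section{Loop product of closed orbits}

\subsection{The products which are not zero}
Parts (1) and (2) of the next lemma are close to lemmas of Barthelm\'e and Mann \cite[\S2.2]{BM}.

\begin{lemma}\label{lem:product}
Let $X\in\tilde x$ and $Y\in\tilde y$ satisfy $a<c<b<d$, and let $p,q\ge1$.
\begin{enumerate}
\item If the pair crosses, then $\la X^p*Y^q\ra\ne0$.
\item If the pair wraps, $h^qb\ge a+1$ and $g^pd\ge c+1$, then $\la X^p*Y^q\ra=0$. For a wrapping pair these inequalities hold for all large $p,q$, and persist when $p,q$ increase.
\item Up to $\Gamma$, all but finitely many such pairs wrap and satisfy $hb\ge a+1$ and $gd\ge c+1$.
\item If $x$ and $y$ are simple, every wrapping pair satisfies the inequalities in (3).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both $g$ and $h$ map $[b,d]$ into itself, so $g^ph^q$ has a fixed point.

(2) We have $c<b<a+1<d<c+1$. Both $g$ and $h$ move the points of $(c,b)$ and $(a+1,d)$ to the right. On the remaining intervals,
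\begin{align*}
&h^qt\ge h^qb\ge a+1\ge g^{-p}t &&\text{for } t\in[b,a+1],\\
&h^qt\ge d\ge g^{-p}(c+1)\ge g^{-p}t &&\text{for } t\in[d,c+1].
\end{align*}
In each line the first or the last inequality is strict. So $g^ph^qt>t$ on $(c,c+1]$, and hence everywhere. The last assertion holds because $h^qb$ increases to $d$ and $g^pd$ increases to $b+1$.

(3) Consider the pairs with $gd<c+1$; these include all crossing pairs. Fix $X$, and use a power of $g$ to put $c$ in a fixed compact subset of $I$. Since $b\le d\le g^{-1}c+1$, the point $(c,d)$ lies in a compact subset of $\Orb$. By (F2) there are finitely many possibilities. For the pairs with $hb<a+1$, fix $Y$, put $b$ in a compact subset of $J$, and use $hb-1\le a\le c$.

(4) If a wrapping pair has $gd<c+1$, then $c<gc<d<gd<c+1$, so $Y$ crosses $gY$. If it has $hb<a+1$, then $a<ha<b<hb<a+1$, so $X$ crosses $hX$.
\end{proof}

\begin{corollary}\label{cor:goldman}
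The sum \eqref{eq:bracket} is finite and skew-symmetric. For the geodesic flow of a closed hyperbolic surface $\Sigma$, suitably oriented, it is the Goldman bracket.
\end{corollary}

\begin{proof}
The first statement follows from Lemma~\ref{lem:product}(2),(3) and \eqref{eq:swap}.

For the geodesic flow, $\Gamma$ consists of all lifts to $\R$ of the elements of $\pi_1(\Sigma)$ acting on the circle at infinity $\R/\Z$. In particular it contains $t\mapsto t+1$. The interval of an axis covers the positively directed arc from the initial to the final endpoint of a geodesic. Fix two such geodesics, and group the pairs $(X,Y+j)$, $j\in\Z$, lying over them, where $Y+j=(h,J+j)$.

If the geodesics cross, exactly one of these pairs is linked. It crosses, its sign is the sign of the intersection, and its term is the closed geodesic in the class of $gh$. This is Goldman's term. If the geodesics do not cross, their arcs are nested, are disjoint, or cover the circle. In the first two cases no pair is linked. In the third case exactly two pairs are linked, with opposite signs. Their terms cancel, because all axes of $gh$ are equivalent under $t\mapsto t+1$.
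\end{proof}

\subsection{The graph of an axis and the zigzag curve}
The \emph{graph} of $X$ is the curve $\{(t,gt):t\in I\}$ in $\Orb$. Let $X,Y$ be axes of distinct closed orbits. If $I$ meets $J$, then $g\neq h$. A \emph{meeting point} of $X$ and $Y$ is a point $t\in I\cap J$ with $gt=ht$. By (F1) applied to $g^{-1}h$, there are at most two meeting points, and $h-g$ changes sign at each.

For continuous functions $\psi,\psi'$ whose difference has isolated zeros, put
\[
\epsilon_t(\psi,\psi')=\tfrac12\big(\text{sign of $\psi'-\psi$ just after $t$}-\text{sign of $\psi'-\psi$ just before $t$}\big).
\]
This is skew-symmetric and invariant under simultaneous conjugation by $\Gamma$. For $t\in I\cap J$, the number $\epsilon_t(g,h)$ is $\pm1$ at a meeting point and $0$ elsewhere.

The next lemma replaces the homotopy invariance of the Goldman bracket. We write the axes of a third closed orbit $w$ as $W=(k,I_W)$.

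\begin{lemma}\label{lem:homotopy}
Let $z\in\Gamma$ and $zt_0>t_0$. Let $K$, possibly all of $\R$, be the component of $\{t:zt>t\}$ containing $t_0$. Let $\psi$ be an increasing homeomorphism of $K$ which commutes with $z$ and satisfies $\psi(u)>u$. Assume that $k-\psi$ has isolated zeros in $K\cap I_W$ for every $W\in\tilde w$. Then
\[
[\la z,t_0\ra,w]=\sum_{W\in\tilde w}\ \sum_{u\in[t_0,zt_0)\cap I_W}\epsilon_u(\psi,k)\,\la zk,u\ra,
\]
provided that the right side has finitely many non-zero terms.
\end{lemma}

\begin{proof}
The right side is a sum over the $\la z\ra$-orbits of pairs $(W,u)$ with $u\in K\cap I_W$. Group its terms by the $\la z\ra$-orbit of $W$. For fixed $W$, the term $\la zk,u\ra$ is independent of $u$.

Suppose that $I_W=K$. Then a power of $z$ fixes $W$ and preserves the sign of $k-\psi$. The numbers $\epsilon_u(\psi,k)$ add up to zero over a period.

Suppose that $I_W\ne K$. By (a), the two intervals have no common endpoint, and $W$ has trivial stabilizer in $\la z\ra$. Near an end of $K\cap I_W$ which is an endpoint of $I_W$, the function $k-\psi$ is negative, because $k$ fixes that point. Near an end which is an endpoint of $K$ it is positive, because $\psi$ extends to fix that point. So the numbers $\epsilon_u(\psi,k)$ add up to $0$ if $K=\R$, and to $\epsilon((z,K),W)$ if $K$ is bounded.

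If $K=\R$, both sides are therefore zero. Otherwise we have obtained \eqref{eq:bracket}, since $\Gamma\backslash(\Gamma/\la z\ra\times\tilde w)=\la z\ra\backslash\tilde w$.
\end{proof}

Let $t$ be a meeting point of $X$ and $Y$. Put $z=gh$, and let $K$ be the component of $\{u:zu>u\}$ containing $t$. The interval $[h^{-1}t,gt]$ is a fundamental domain for $z$ on $K$. The \emph{zigzag} of $(X,Y,t)$ is the map $\psi$ on $K$ defined by
\begin{equation}\label{eq:zigzag}
\psi=h\ \text{ on }[h^{-1}t,t],\qquad \psi=g\ \text{ on }[t,gt],\qquad \psi z=z\psi .
\end{equation}
It is continuous at $t$ because $ht=gt$, and at $gt$ because $z\psi(h^{-1}t)=ght=g^2t$. So it is an increasing homeomorphism of $K$ with $\psi(u)>u$. Its graph alternates between translates of the graphs of $X$ and $Y$, as the zigzag curve of \cite{CK} alternates between lifts of two geodesics.

\subsection{Axes which are far apart}
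Let
\[
T=\{(t^1,t^2,t^3):t^1<t^2<t^3<t^1+1\}.
\]
The following is Thurston's extended convergence property \cite{Thurston}. We give a short proof.

\begin{lemma}\label{lem:triples}
If $\gamma_n\in\Gamma$ takes a relatively compact sequence of $T$ to a relatively compact sequence of $T$, then $\gamma_n$ has a constant subsequence. Moreover, $\Gamma\backslash T$ is compact.
\end{lemma}

\begin{proof}
We may assume that $P_n\to P$ and $\gamma_nP_n\to Q$ in $T$. By (F2) there are periodic points $(e,f)$ and $(e',f')$ with
\[
P^1<e<P^2<e'<f<P^3<f'<P^1+1 .
\]
Along a subsequence, the images of $e,e',f,f'$ under $\gamma_n$ converge to numbers
\[
Q^1\le E\le Q^2\le E'\le F\le Q^3\le F'\le Q^1+1 .
\]
If $E<F$, then $(E,F)\in\Orb$. Otherwise $E'=Q^2$ and $(E',F')\in\Orb$. By (F2), the images of one of the two periodic points are eventually constant. So $\gamma_n=\gamma\alpha^{j_n}$, where $\alpha\neq1$ has a fixed point.

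If $j_n$ has no constant subsequence, we may assume that $j_n\to+\infty$, after inverting $\alpha$ if necessary. At least two coordinates of $P$ are not repelling fixed points of $\alpha$. The corresponding coordinates of $\alpha^{j_n}P_n$ converge to attracting fixed points, which differ by an integer. This contradicts $\gamma^{-1}Q\in T$.

Thus $\Gamma$ acts properly discontinuously on $T\cong\R^3$, and it acts freely by (F1). The quotient is a three-manifold homotopy equivalent to $M$. Its third homology with $\Z/2$ coefficients is non-zero, so it is compact.
\end{proof}

\begin{lemma}\label{lem:collapse}
Let $Y_n=(h_n,J_n)$ be distinct axes of one closed orbit. Let $t_n$ be meeting points of $X$ and $Y_n$, with $t_n\to t\in I$. Then there is a $c\in\{t,gt\}$ such that, along a subsequence, $h_ns\to c+1$ for every $s\in(c,c+1)$.
\end{lemma}

\begin{proof}
The interval $J_n=(c_n,d_n)$ contains $[t_n,gt_n]$. By (F2) these points leave every compact subset of $\Orb$. So along a subsequence $J_n\to(c,c+1)$, where $c\le t<gt\le c+1$.

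Let $c<s_1<s<c+1$. For large $n$ we have $s<h_ns<d_n$. Write $Y_n=\gamma_nY_0$, choosing $\gamma_n$ so that $\sigma_n=\gamma_n^{-1}s$ stays in a compact subset of $J_0$. Since $c_0<\gamma_n^{-1}s_1<\sigma_n$, the triples
\[
(\gamma_n^{-1}s_1,\ h_0\sigma_n,\ d_0)
\]
are relatively compact in $T$. Their images are $(s_1,h_ns,d_n)$. The $\gamma_n$ are distinct, so Lemma~\ref{lem:triples} forces $h_ns\to c+1$.

If $c=t$ we are done. Otherwise take $s\in(c,t)$. Then $gt_n=h_nt_n\ge h_ns\to c+1$, so $gt=c+1$. In this case replace $c$ by $c+1$.
\end{proof}

Let $x,y,w$ be distinct closed orbits. A \emph{configuration centered at $x$} is a tuple $(X,Y,W,t,u)$ with $X\in\tilde x$, $Y\in\tilde y$ and $W\in\tilde w$, where $t$ is a meeting point of $X,Y$, and $u\in[t,gt]$ is a meeting point of $X,W$. Both $gh$ and $k$ move $u$ to the right, so $\la ghk,u\ra$ is defined.

\begin{lemma}\label{lem:finite}
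Up to $\Gamma$, there are only finitely many
\begin{enumerate}
\item triples $(X,Y,t)$, with $t$ a meeting point, such that $\la gh,t\ra\ne0$;
\item configurations such that $\la ghk,u\ra\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that there are infinitely many. Using $\Gamma$ and passing to a subsequence, we fix $X$ and assume that $t_n\to t\in I$.

(1) We may assume that the $Y_n$ are distinct. Take $c$ from Lemma~\ref{lem:collapse}. Since $c\in I$, we can choose $s\in(c,gc)$. Then $gh_ns\to gc+1>s+1$. By (b), $gh_n$ has no fixed point for large $n$, a contradiction.

(2) We may also assume that $u_n\to u\in[t,gt]$, and that each of the sequences $(Y_n,t_n)$ and $(W_n,u_n)$ is either constant or has distinct axes. They are not both constant. In each case we show that a conjugate of $gh_nk_n$ moves a point by more than $1$, contradicting (b).

Suppose that $Y_n$ is constant. Lemma~\ref{lem:collapse} gives $e\in\{u,gu\}$ such that $ghk_ns\to ghe+1$ for $s\in(e,e+1)$. Since $e\in[t,g^2t]=[t,ght]$, we have $ghe>e$. Take $s$ close to $e$.

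Suppose now that the $Y_n$ are distinct. There is a $c\in\{t,gt\}$ with $gh_ns\to gc+1$ for $s\in(c,c+1)$. If $W_n$ is constant, then $kgh_ns\to kgc+1$. Since $gt\in[u,gu]=[u,ku]\subset I_W$, we have
\[
kgc\ge kgt>gt\ge c .
\]
Take $s$ close to $c$.

Finally, suppose that the $W_n$ are distinct too. By Lemma~\ref{lem:collapse}, each point outside a discrete set is moved to the right by $k_n$ for large $n$. Choose such a point $c'\in(c,gc)$, and take $s\in(c,c')$. For large $n$,
\[
k_ngh_ns>k_n(c'+1)>c'+1>s+1. \qedhere
\]
\end{proof}

\subsection{The Jacobi identity}

\begin{theorem}\label{thm:jacobi}
The bracket \eqref{eq:bracket} satisfies the Jacobi identity.
\end{theorem}

\begin{proof}
By skew-symmetry it suffices to consider distinct closed orbits $x,y,w$. Define
\[
S(x;y,w)=\sideset{}{'}\sum\ \epsilon_t(g,h)\,\epsilon_u(g,k)\,\la ghk,u\ra .
\]
The sum is over the $\Gamma$-orbits of configurations centered at $x$. The prime means that a term has weight $\frac12$ when $u$ is an endpoint of its range $[t,gt]$. By Lemma~\ref{lem:finite}(2), this is a finite sum with rational coefficients. We prove that
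\begin{align}
[[x,y],w]&=S(x;y,w)-S(y;x,w),\label{eq:J1}\\
S(x;y,w)&=S(x;w,y).\label{eq:J2}
\end{align}
Summing \eqref{eq:J1} over cyclic permutations and using \eqref{eq:J2} then gives zero.

Apply Lemma~\ref{lem:homotopy} with $z=\psi=g$ to the orbit $y$. Its finiteness hypothesis holds by Lemma~\ref{lem:finite}(1). We obtain
\begin{equation}\label{eq:meet}
[x,y]=\sum\epsilon_t(g,h)\,\la gh,t\ra,
\end{equation}
summed over the $\Gamma$-orbits of all triples $(X,Y,t)$ with $t$ a meeting point. Note that $\Gamma$ acts freely on these triples.

Fix one triple, whether or not its term is zero, and let $\psi$ be its zigzag \eqref{eq:zigzag}. Since $w\ne x,y$, the function $k-\psi$ has isolated zeros in $K\cap I_W$. At the corner $t$, for $t\in I_W$, (F1) gives
\[
\epsilon_t(\psi,k)=\tfrac12\epsilon_t(h,k)+\tfrac12\epsilon_t(g,k).
\]
The same holds at the corner $h^{-1}t$, with the pieces $z^{-1}gz$ and $h$. We move the half belonging to $z^{-1}gz$ to the point $gt$ by applying $z$. Lemma~\ref{lem:homotopy}, with $t_0=h^{-1}t$, now gives
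\[
[\la gh,t\ra,w]=\sum_{W}\ \sideset{}{'}\sum_{u\in[t,gt]}\epsilon_u(g,k)\la ghk,u\ra
+\sum_{W}\ \sideset{}{'}\sum_{u\in[h^{-1}t,t]}\epsilon_u(h,k)\la ghk,u\ra ,
\]
where $u\in I_W$ in both sums. After applying $h$ to $(W,u)$, the second sum becomes
\[
\sum_{W}\ \sideset{}{'}\sum_{u\in[t,ht]}\epsilon_u(h,k)\la hgk,u\ra .
\]
The two sums run over configurations centered at $x$ and at $y$. They are finite by Lemma~\ref{lem:finite}(2), which justifies the use of Lemma~\ref{lem:homotopy}. Multiply by $\epsilon_t(g,h)=-\epsilon_t(h,g)$ and add over all the triples in \eqref{eq:meet}. This proves \eqref{eq:J1}.

For \eqref{eq:J2}, consider the map
\[
(X,Y,W,t,u)\longmapsto(X,W,gY,u,gt).
\]
The condition $t\le u\le gt$ is equivalent to $u\le gt\le gu$. So this is a $\Gamma$-equivariant bijection between the configurations in the two sums, and it preserves signs and weights. It also preserves the terms:
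\[
\la gk\,(ghg^{-1}),gt\ra=\la kgh,t\ra=\la kgh,u\ra=\la ghk,u\ra .
\]
The first two equalities follow from \eqref{eq:rules}, since $t\le u<ku<kght$. The last is \eqref{eq:swap}.
\end{proof}

\section{Study of the terms of the bracket of two powers}

\subsection{Limits of two equal terms}
Let $(X,Y)$ and $(X',Y')$ be linked pairs. Primed letters refer to the second pair. In this subsection we assume that
\begin{equation}\label{eq:equal}
\la X^p*Y^q\ra=\la X'^p*Y'^q\ra\ne0
\end{equation}
along a sequence of exponents $(p,q)$ of one of two kinds:
\begin{enumerate}[label=(\Roman*)]
\item $p=1$ and $q\to\infty$;
\item $p,q\to\infty$, and both pairs cross.
\end{enumerate}
We omit the index of the sequence. Put $v=g^ph^q$, and let $(v,K)$ be its axis with $K\supset I\cap J$. We claim that
\begin{equation}\label{eq:limits}
K\to(c,s),\qquad h^qK=g^{-p}K\to(r,d)\qquad\text{in }\Orb,
\end{equation}
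where $s=gd$ and $r=g^{-1}c$ in case (I), while $s=b$ and $r=a$ in case (II).

In both cases $v$ converges to the constant $s$, locally uniformly on $(c,c+1)$. Also $I\cap J\subset(c,s)$. By (b), $s\le c+1$. The point $s$ is not fixed by $h$, by (c) in case (I) and by (a) in case (II). Hence $c<s<c+1$, and $K\to(c,s)$. The second limit follows by applying $g^{-1}$ in case (I), and by exchanging $X$ and $Y$ in case (II).

Since $h$ fixes $c$ but not $s$, the point $(c,s)$ is not periodic. All of this holds for the primed pair as well.

\begin{lemma}\label{lem:conjugator}
Along a subsequence, there are elements $\gamma$ taking $(v',K')$ to $(v,K)$ such that $\gamma$ or $h^q\gamma$ is constant.
\end{lemma}

\begin{proof}
Fix $t\in I\cap J$ and $t'\in I'\cap J'$. By \eqref{eq:limits}, the triples formed by $t'$ and the endpoints of $K'$ converge in $T$. We apply Lemma~\ref{lem:triples} to their images.

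Elements $\gamma$ taking $(v',K')$ to $(v,K)$ exist by \eqref{eq:equal}. After multiplying by a power of $v$, we may assume that $\gamma t'\in[h^{-q}t,g^pt]$. Suppose first that $\gamma t'\in h^{-j}[h^{-1}t,t]$ with $0\le j<q$. Along a subsequence one of the following holds.
\begin{itemize}
\item $j$ is constant. Then $\gamma t'$ stays in a compact subset of $(c,s)$, so $\gamma$ has a constant subsequence.
\item $q-j$ is constant. Then $h^q\gamma t'$ stays in a compact subset of $(r,d)$, so $h^q\gamma$ has a constant subsequence.
\item $j\to\infty$ and $q-j\to\infty$. Since $s\in(c,c+1)$ and $r\in(d-1,d)$, \eqref{eq:limits} gives $h^jK\to(c,d)$. Also $h^j\gamma t'\in[h^{-1}t,t]$. So $h^j\gamma$ has a constant subsequence. Its value takes $(c',s')$ to the periodic point $(c,d)$, which is impossible.
\end{itemize}

Suppose next that $\gamma t'\in g^j[t,gt]$ with $0\le j<p$. If $j$ is constant, as it is in case (I), then $\gamma t'$ stays in a compact subset of $(c,s)$, and we conclude as before. In case (II) there are two more possibilities. If $p-j$ is constant, then $g^{-p}\gamma t'$ stays in a compact subset of $(a,d)$. So $g^{-p}\gamma=h^q(v^{-1}\gamma)$ has a constant subsequence, and we replace $\gamma$ by $v^{-1}\gamma$. If $j\to\infty$ and $p-j\to\infty$, then $g^{-j}K\to(a,b)$ and $g^{-j}\gamma t'\in[t,gt]$. This gives the same contradiction as above.
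\end{proof}

\begin{lemma}\label{lem:distinct}
\begin{enumerate}
\item In case (I), suppose that $Y=Y'$ is non-power and that $X$ crosses $Y$. Then $X=h^lX'$ for some $l\in\Z$.
\item In case (II), suppose that both pairs belong to $\tilde x\times\tilde y$, where $x,y$ are non-power, and that $x^p\ne y^q$ along the sequence. Then the two pairs lie in the same $\Gamma$-orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\gamma$ from Lemma~\ref{lem:conjugator}.

(1) If $h^q\gamma$ is constant, then so is $v\gamma=gh^q\gamma$. So we may assume that $\gamma$ is constant. By \eqref{eq:limits} it fixes $c$, hence $\gamma=h^l$. From $\gamma g'h^q\gamma^{-1}=gh^q$ we get $g=h^lg'h^{-l}$. Therefore $h^lI'$ is an integer translate of $I$, and it meets $J$. Since $I\cup J$ has length less than $1$, we have $h^lI'=I$.

(2) If $\gamma$ is constant, it takes $(c',b')$ to $(c,b)$. So it takes $Y'$ to $Y$ and $X'$ to $X$, as required. Otherwise $\delta=h^q\gamma$ is constant and takes $(c',b')$ to $(a,d)$. Then $\delta Y'=X$ and $\delta X'=Y$, so $x=y$ and
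\[
h^pg^q=\delta v'\delta^{-1}=h^qvh^{-q}=h^qg^p .
\]
Thus $h^{p-q}=g^{p-q}$. As $g$ and $h$ have different fixed sets, $p=q$. This contradicts $x^p\ne y^q$.
\end{proof}

\subsection{Counting intersections}

\begin{proof}[Proof of the Counting Theorem]
By Lemma~\ref{lem:product}(2),(3), all the non-zero terms in \eqref{eq:powers} come from a finite set of pairs which does not depend on $p,q$. For large $p,q$ the wrapping pairs among them contribute zero, by Lemma~\ref{lem:product}(2). The crossing pairs contribute non-zero terms, by Lemma~\ref{lem:product}(1). By Lemma~\ref{lem:distinct}(2), these terms are distinct once $p,q$ are large and $x^p\ne y^q$. There are $i^+(x,y)$ crossing pairs of sign $+1$ and $i^+(y,x)$ of sign $-1$.
\end{proof}

\begin{corollary}\label{cor:nonzero}
Let $\xi$ be an integer combination of closed orbits in which $x$ has non-zero coefficient. If $y$ is non-power and $i^+(x,y)>0$, then $[\xi,y^q]\ne0$ for all large $q$.
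\end{corollary}

\begin{proof}
Choose crossing axes $X$ of $x$ and $Y$ of $y$. The terms of $[\xi,y^q]$ come from finitely many $\la h\ra$-orbits of axes $X'$ linked with $Y$, independently of $q$. By Lemma~\ref{lem:distinct}(1), for large $q$ only the orbit of $X$ gives the term $\la X*Y^q\ra$. So this term does not cancel.
\end{proof}

\begin{proof}[Proof of the Existence Theorem]
By Corollary~\ref{cor:goldman} and Theorem~\ref{thm:jacobi}, only the statement about the center remains. Let $\xi\neq0$ and let $x$ appear in $\xi$. By (F2), the lozenge of an axis of $x$ contains a periodic point. So $i^+(x,y)>0$ for some non-power $y$, and $\xi$ is not central by Corollary~\ref{cor:nonzero}.
\end{proof}

\subsection{Characterization of simple orbits via powers}

\begin{proof}[Proof of the characterization]
If $x$ is simple, no two of its axes cross. By Lemma~\ref{lem:product}(4),(2), every wrapping pair contributes zero for all exponents. So (1) implies (2). Clearly (2) implies (3). If $x$ is not simple, Corollary~\ref{cor:nonzero} with $\xi=y=x$ gives $[x,x^n]\ne0$ for all large $n$. So (3) implies (1).
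\end{proof}

\subsection{Characterization of hyperbolic manifolds via chains}
Let $X=(g,I)$ be an axis of a non-power orbit $x$. The chain of $x$ consists of the iterates of the orbits whose intervals are $(a,b)+j$ and $(b,a+1)+j$, for $j\in\Z$. Let $\mathcal F$ be the family of all $\Gamma$-translates of these intervals. Following Barbot, call the chain \emph{simple} if no two members of $\mathcal F$ cross.

We use one further theorem of Barbot \cite{Barbot2}. It says that the fundamental group of an embedded incompressible torus preserves a bi-infinite chain of lozenges with periodic corners, and that no translate of a corner lies in one of these lozenges. In our terms, if $M$ contains such a torus, then some chain is simple. In the other direction, chains in atoroidal manifolds were studied in \cite{BF} using a transverse pseudo-Anosov flow. We give a direct argument for what we need.

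\begin{theorem}\label{thm:chain}
A chain spans an abelian subalgebra if and only if it is simple. In that case $\Gamma$ contains $\Z^2$.
\end{theorem}

\begin{proof}
If two members of $\mathcal F$ cross, the Counting Theorem gives two orbits in the chain with non-zero bracket. If none cross, all the non-power orbits in the chain are simple, and all brackets vanish by Lemma~\ref{lem:product}(4),(2).

Assume that the chain is simple. Any two members of $\mathcal F$ properly contained in $I$ are nested or disjoint. We claim that these members do not cover $I$. Otherwise, by compactness and connectedness, one of them, $J=(c,d)$, contains an interval $[t,gt]$. By (a), both $c$ and $d$ lie in $I$. Then $c<gc<d<gd<b$, so $J$ crosses $gJ$, a contradiction. Choose $u\in I$ lying in none of these members.

Since $\Gamma\backslash T$ is compact, there are $\gamma_j\in\Gamma$ such that the triples
\[
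\gamma_j(a+j,\ u+j,\ b+j)
\]
converge in $T$ along a subsequence. Take large $j\ne l$ in this subsequence. Each of the intervals $\gamma_j(I+j)$ and $\gamma_l(I+l)$ contains both middle points, and their union has length less than $1$. They do not cross, so they are nested. By the choice of $u$, they are equal.

Thus $\gamma=\gamma_l^{-1}\gamma_j$ takes $I$ to $I+(l-j)$. The non-power axes over these two intervals have the same element $g$, so $\gamma$ commutes with $g$. By (b), no non-zero power of $\gamma$ has a fixed point. Hence $g$ and $\gamma$ generate a subgroup isomorphic to $\Z^2$.
\end{proof}

\begin{proof}[Proof of the characterization]
If $M$ is hyperbolic, then $\Gamma$ does not contain $\Z^2$. By Theorem~\ref{thm:chain}, no chain spans an abelian subalgebra. Conversely, suppose that $M$ is neither hyperbolic nor Seifert fibered. Since $M$ is orientable and irreducible, the Geometrization Theorem gives an embedded incompressible torus. By Barbot's theorem some chain is simple, and by Theorem~\ref{thm:chain} it spans an abelian subalgebra.
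\end{proof}

\end{document}
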